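\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\s}{\mathbf{S}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bminflaw}{\mu_{\mathrm{BM}}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The Brownian map in three-space]{The Brownian map in three-space: \\ Isometric embeddings of fractal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brownian map, the scaling limit of uniformly random planar maps, is a surface in $\R^3$. More precisely, it is almost surely isometric to a topological sphere in $\R^3$ on which distances are measured by the Euclidean length of paths. The same holds for the $\gamma$-Liouville quantum gravity sphere for every $\gamma\in(0,2)$. \medskip

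\noindent Both results come from a deterministic counterpart of the Nash--Kuiper theorem for fractal metrics. We show that every purely $2$-unrectifiable geodesic metric on the two-sphere is induced by an embedding into $\R^3$. No assumption is made on dimension, curvature or doubling. For the Brownian map, we deduce unrectifiability from the results of Miller and Qian on geodesics between exceptional points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Background and overview}

The Brownian map $(\CS,d,\nu)$ is the Gromov--Hausdorff limit of large uniform quadrangulations \cite{LG13,Mie}. It is a geodesic space which is homeomorphic to $\s^2$ \cite{LGP} and has Hausdorff dimension $4$ \cite{LG07}. It is equivalent to the Liouville quantum gravity (LQG) sphere with parameter $\sqrt{8/3}$ \cite{MS}, and LQG carries a canonical metric for every $\gamma\in(0,2)$ \cite{GM}.

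These spaces are called random surfaces, and they are usually drawn as crumpled spheres in three-space. The drawings come from discrete approximations and distort lengths. The present work asks whether the limiting object can be drawn exactly. \emph{Is there a sphere in $\R^3$ whose path metric is the Brownian metric?}

For smooth metrics, the answer to the corresponding question is the theorem of Nash and Kuiper \cite{Nash,Kuiper}. Burago and Zalgaller treated polyhedral metrics \cite{BZ}. The answer is negative for general geodesic metrics. By Rademacher's theorem, a Finsler sphere which is not Riemannian has no length-preserving map into any Euclidean space \cite{Pet,LD}. Since such a sphere is a Gromov--Hausdorff limit of Riemannian ones, being a limit of polyhedra is not enough.

Petrunin \cite{Pet} characterized the compact spaces with an intrinsic isometry into $\R^n$ as inverse limits of $n$-dimensional Euclidean polyhedra. Minemyer \cite{Min} embedded such spaces into $\R^{2n+1}$, and Le Donne \cite{LD} embedded sub-Riemannian manifolds. For spaces of finite Hausdorff dimension, \cite{LD} also gives Lipschitz embeddings into a space of large dimension, with no lower bound on lengths; see \cite{Ole} for recent work on length distortion. For random surfaces, the known results on Euclidean embeddings point in the other direction. Neither the Brownian map \cite{Tro} nor LQG \cite{Hug} embeds quasisymmetrically into any $\R^n$, although the Brownian map has conformal dimension two \cite{MT}. To our knowledge, no length-preserving map from one of these spaces into a Euclidean space was known in any dimension.

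What distinguishes the Brownian map from a Finsler sphere is the behavior of its geodesics. Le Gall \cite{LG10} discovered that geodesics towards a typical point merge. Miller and Qian \cite{MQ} described all geodesics simultaneously: each one runs along geodesics between typical points, and few disjoint geodesics can leave a common point (see also \cite{LGstar}, and \cite{BK} for LQG). We will see that this leaves room for only one tangent direction at almost every point of a curve. Since all norms on a line are Euclidean, the Finsler obstruction disappears. Most of this article is devoted to showing that nothing else stands in the way, even in dimension three.

\subsection{Isometric embeddings of random surfaces}

A map $\iota$ from a metric space $X$ to $\R^3$ is an \emph{isometric embedding} if it is a homeomorphism onto its image and $\len(\iota\circ\omega)=\len(\omega)$ for every path $\omega$ in $X$, rectifiable or not. We write $\bminflaw$ for the infinite measure on Brownian map instances, as in \cite{MQ}. By scaling, the next statement also holds for the Brownian map of unit area.

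\begin{theorem}[The Brownian map is a surface in $\R^3$]
\label{thm:bm}
For $\bminflaw$ a.e.\ instance $(\CS,d,\nu)$ there is an isometric embedding $\iota\colon\CS\to\R^3$. In particular, $\Sigma=\iota(\CS)$ is a topological sphere and, for all $x,y\in\CS$,
\[ d(x,y)=\min\{\text{Euclidean length of a path in $\Sigma$ from $\iota(x)$ to $\iota(y)$}\}.\]
\end{theorem}

The dimension $3$ is optimal, as a sphere does not embed into the plane. Since $\nu$ is a Hausdorff measure for $d$ \cite{LGH}, the compact set $\Sigma$ determines the whole metric measure space.

\begin{theorem}[LQG spheres]
\label{thm:lqg}
Fix $\gamma\in(0,2)$. The $\gamma$-LQG sphere of \cite{DMS}, equipped with its LQG metric, a.s.\ has an isometric embedding into $\R^3$.
\end{theorem}

\subsection{A Nash--Kuiper theorem for unrectifiable spheres}

A \emph{geodesic sphere} is a geodesic metric space homeomorphic to $\s^2$. A metric space is \emph{purely $2$-unrectifiable} if it contains no bi-Lipschitz image of a compact subset of $\R^2$ of positive area. A \emph{near-homeomorphism} is a uniform limit of homeomorphisms. For a geodesic sphere $X$, let $\CA(X)$ be the set of maps $f\colon X\to\R^3$ with $\Lip f<1$ which are near-homeomorphisms onto a smoothly embedded sphere.

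\begin{theorem}
\label{thm:main}
Let $X$ be a purely $2$-unrectifiable geodesic sphere. Then $\CA(X)$ is non-empty, and each of its elements is a uniform limit of isometric embeddings of $X$ into $\R^3$.
\end{theorem}

The Finsler example shows that the hypothesis cannot be dropped. Theorems~\ref{thm:bm} and~\ref{thm:lqg} follow by combining Theorem~\ref{thm:main} with the next result.

\begin{theorem}
\label{thm:unrect}
The Brownian map and the $\gamma$-LQG spheres, $\gamma\in(0,2)$, are a.s.\ purely $2$-unrectifiable.
\end{theorem}

As in the smooth theory, the embeddings are far from unique, and we do not single out a canonical one. We also do not treat surfaces of higher genus.

\subsection{Outline}

Section~\ref{sec:prelim} lists the results that we quote and constructs fine triangulations of a geodesic sphere. Theorem~\ref{thm:unrect} is proved in Section~\ref{sec:unrect}, which is the only probabilistic part of the article.

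The proof of Theorem~\ref{thm:main} improves a map $f_0\in\CA(X)$ in three stages. In Section~\ref{sec:lengths} we add many coordinates to a small perturbation of $f_0$, so that lengths are almost preserved. The geometric input is a metric form of Moore's triod theorem \cite{Moore}: the points with two independent tangent directions form a rectifiable set. The perturbations are in the spirit of Bate \cite{Bate}.

In Section~\ref{sec:factor} we show that any Lipschitz map from a geodesic sphere to $\R^N$ approximately factors through a smooth Riemannian sphere, with almost no loss in the Lipschitz constant. We tighten fine graphs into saddle polyhedra, an idea of Petrunin and Stadler \cite{PS}. We then compare the polyhedra through their subharmonic conformal factors, following Reshetnyak's point of view \cite{Res}.

In Section~\ref{sec:embed} we embed this Riemannian sphere close to $f_0$. It is enough to untangle one of the two coordinates along the surface, because the normal direction can absorb the folds of the other. The Nash--Kuiper theorem then produces a better element of $\CA(X)$, and we pass to the limit as in \cite{Pet,LD}.

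\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

Throughout, $(X,d)$ is a geodesic sphere and $\|\cdot\|$ is the uniform norm. We often write $F\omega$ for $F\circ\omega$. The distance between the endpoints of a path $\omega$ is denoted by $\Delta(\omega)$. A \emph{curve} is a Lipschitz path, and $|\omega'|$ is its metric speed. We fix a dense sequence $(a_i)$ in $X$ and set $\varphi_i=d(a_i,\cdot)$. Since $d(x,y)=\sup_i(\varphi_i(y)-\varphi_i(x))$, every curve satisfies
\begin{equation}
\label{eq:speed}
|\omega'|=\sup_i\,(\varphi_i\omega)'=\sup_i|(\varphi_i\omega)'|\quad\text{a.e.}
\end{equation}
On a geodesic space, a bound on the Lipschitz constant can be checked locally or along curves. Length is lower semicontinuous under uniform convergence.

\subsection{Results that we use}

\begin{enumerate}[(A)]
\item\label{A} \cite[Theorems~1.4 and~1.7]{MQ}. For $\bminflaw$ a.e.\ instance the following hold. The set of points from which there emanate four otherwise disjoint geodesics has Hausdorff dimension at most $1$. If $\omega\colon[0,T]\to\CS$ is a geodesic, $0<s<t<T$ and $\eps>0$, then every geodesic whose endpoints are close enough to $\omega(s)$ and $\omega(t)$ contains $\omega([s+\eps,t-\eps])$.

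\item\label{B} \cite[Section~4]{ACP}. Every Borel set $E\subseteq\R^2$ of zero area has a weak tangent field. This is a Borel assignment of a line $\tau(z)$ through the origin to each $z\in E$ such that every planar curve $\omega$ satisfies $\omega'(t)\in\tau(\omega(t))$ for a.e.\ $t$ with $\omega(t)\in E$.

\item\label{Cc} \cite{JL,BBE}. There is a universal constant $C_*$ with the following property. For each $s>0$, the vertices of a finite connected planar graph with positive edge lengths can be covered by three families of sets of diameter at most $C_*s$, so that distinct sets of the same family are at distance at least $s$.

\item\label{D} \cite{Nash,Kuiper}. A smooth embedding of a closed Riemannian surface into $\R^3$ with Lipschitz constant less than $1$ is a uniform limit of $C^1$ isometric embeddings.
\end{enumerate}

\subsection{Triangulations}

Approximations like the following one are standard; compare \cite{PS,NR}.

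\begin{lemma}
\label{lem:triang}
Let $A\subseteq X$ be finite and $\delta>0$. There is a simplicial triangulation of $X$ whose vertex set contains $A$, whose triangles have diameter at most $\delta$, and whose graph metric $d_T$ satisfies $d\le d_T\le d+\delta$ on the vertices. Here the edge $xy$ is given the length $d(x,y)$.
\end{lemma}

\begin{proof}
Suppose that $G\subseteq X$ is a finite graph whose edges are geodesics. Any two points can be joined by a geodesic whose union with $G$ is again such a graph. Indeed, start with any geodesic and, for each edge in turn, replace the part between its first and last visits to that edge by a segment of the edge.

Fix $\delta'>0$ and identify $X$ topologically with $\s^2$. Cover it by finitely many round discs $B(z_i,r)$ with $r$ so small that each $B(z_i,3r)$ has $d$-diameter at most $\delta'$. Adding one short geodesic at a time, we put into $G$ a closed broken geodesic which follows $\partial B(z_i,2r)$ closely enough to separate $B(z_i,r)$ from the complement of $B(z_i,3r)$. Now every face of $G$ has diameter at most $\delta'$. Next add geodesics between all pairs of points of a finite $\delta'$-net containing $A$. Finally, subdivide the edges into pieces of length at most $\delta'$ and join every vertex to a nearest point of the net.

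The resulting graph is connected, and each of its points is within graph distance $2\delta'$ of the net. Its faces are open discs. Cone off each face from an interior point and take two barycentric subdivisions. Every new vertex is joined to $G$ by a bounded number of edges of length at most $\delta'$. Hence $d_T\le d+C\delta'$ for a universal $C$.
\end{proof}

\begin{lemma}
\label{lem:scale}
There is a universal $\kappa>0$ such that for each $r>0$ there is a $1$-Lipschitz map $H_r$ from $X$ to a Euclidean space with $|H_r(x)-H_r(y)|\ge\kappa r$ whenever $d(x,y)\ge r$.
\end{lemma}

\begin{proof}
Let $s=r/(C_*+2)$. By (\ref{Cc}) and Lemma~\ref{lem:triang} with $\delta=s/10$, we can cover $X$ by three finite families of sets of diameter at most $(C_*+1)s$, with distance more than $s/2$ between distinct sets of a family. Let $H_r$ have the coordinate $3^{-1/2}(s/4-d(\cdot,U))_+$ for each of these sets $U$. Within a family the supports are disjoint, so $H_r$ is $1$-Lipschitz. If $x\in U$ and $d(x,y)\ge r$, the coordinate for $U$ equals $3^{-1/2}s/4$ at $x$ and vanishes at $y$.
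\end{proof}

\section{Random spheres are purely unrectifiable}
\label{sec:unrect}

In this section we prove Theorem~\ref{thm:unrect}. For the Brownian map, the point is that a rectifiable piece would consist of geodesic stars with four arms. For LQG we look at annuli around a density point.

\subsection{The Brownian map}

\begin{proof}[Proof of Theorem~\ref{thm:unrect} for the Brownian map]
We work with an instance $X=\CS$ satisfying (\ref{A}). Fix a geodesic between each pair $a_k,a_l$, and let $Y$ be the countable set of points which these geodesics visit at rational times. By (\ref{A}), every non-trivial geodesic contains a point of $Y$.

Suppose that a geodesic from $x$ to $a_i$ and a geodesic from $x$ to $a_j$ meet at a point $z\ne x$. Choose $y\in Y$ on a geodesic from $x$ to $z$. Then $y$ lies on geodesics from $x$ to both $a_i$ and $a_j$, so
\begin{equation}
\label{eq:countable}
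(\varphi_i-\varphi_j)(x)\in(\varphi_i-\varphi_j)(Y).
\end{equation}

Assume now that $E\subseteq\R^2$ is compact with positive area and that $\psi\colon E\to\CS$ is $M$-bi-Lipschitz. Extend each $\varphi_i\psi$ to a Lipschitz function on $\R^2$, and let $\xi_i$ be its gradient. The gradient of a Lipschitz function vanishes a.e.\ on each level set. Hence, for a.e.\ $p\in E$, the relation \eqref{eq:countable} at $x=\psi(p)$ forces $\xi_i(p)=\xi_j(p)$.

The restriction of $\psi$ to any line extends to a curve, by filling the gaps with geodesics. Applying \eqref{eq:speed} to these curves in both orientations and using Fubini's theorem, we find that for a.e.\ $p\in E$ and all rational $v\in\R^2$,
\[ \sup_i\xi_i(p)\cdot v=\sup_i\xi_i(p)\cdot(-v)\ge|v|/M.\]
The closed convex hull of the $\xi_i(p)$ is therefore centrally symmetric with non-empty interior. So the $\xi_i(p)$ take at least four different values. By the previous paragraph, geodesics from $\psi(p)$ to the four corresponding points $a_i$ are disjoint except at $\psi(p)$. As this holds for a.e.\ $p\in E$, the centers of such stars have dimension at least $2$. This contradicts (\ref{A}).
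\end{proof}

\subsection{Liouville quantum gravity}

Let $h$ be a whole-plane Gaussian free field and let $D$ be its $\gamma$-LQG metric. We use the following facts. The metric $D$ is geodesic and induces the Euclidean topology. Its internal metric on an open set is determined by $h$ on that set, and it is covariant under translations and dilations. Adding a constant to $h$ rescales $D$, and adding a continuous function changes $D$ in a locally bi-Lipschitz way \cite{GM}. Every non-empty open set has $D$-dimension $d_\gamma>2$ \cite{GP}.

Let $U_k(z)$ be the open annulus around $z$ with radii $8^{-k}/4$ and $3\cdot8^{-k}/4$. By \cite[Lemma~3.1]{GMloc}, for each $a>0$ there is $p_0<1$ with the following property. If each event $G_k$ is determined by $h|_{U_k(z)}$ modulo constants and has probability at least $p_0$, then the probability that none of the $G_k$ with $K/2\le k\le K$ occurs is $O(e^{-aK})$.

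Away from its two marked points, the field of a quantum sphere is a whole-plane field plus a continuous function \cite{DMS}. The marked points have logarithmic singularities of strength $\gamma<2/\gamma+\gamma/2$, so the metric extends to them and gives a geodesic sphere \cite{DFGPS}. It thus suffices to treat $D$.

\begin{proof}[Proof of Theorem~\ref{thm:unrect} for LQG]
Fix $M\ge1$. Let $S$ be the middle circle of $U=U_k(z)$ and let $\rho=D(S,\partial U)$. Call $U$ \emph{good} if
\begin{enumerate}[(i)]
\item the internal diameter of $S$ in $U$ is at most $C\rho$, and
\item no $\delta$-dense subset of the unit disc has a map into the $\rho/4$-neighborhood of $S$ which multiplies all distances by factors in $[\rho/(10M^2),\rho/10]$.
\end{enumerate}
This event is determined by $h|_U$ modulo constants, and its probability does not depend on $k$ or $z$. If (ii) failed for all $\delta$, compactness would give a bi-Lipschitz image of the disc. By invariance of domain it would contain an open set, of dimension $2$, which is impossible. We can thus choose $C$ and $\delta$ so that $U$ is good with probability as close to $1$ as we like. A union bound over a grid of mesh $8^{-K}/100$ and the Borel--Cantelli lemma show that, a.s., every point is surrounded by arbitrarily small good annuli.

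Suppose that $\psi\colon E\to(\C,D)$ is $M$-bi-Lipschitz, with $E$ compact, and that $0$ is a density point of $E$. Fix a small $\eta>0$ and a unit vector $e$. For all small $t$ there is $p(t)\in E$ with $|p(t)-te|\le\eta t$. Take a very small good annulus around $\psi(0)$. As $t$ increases, $\psi(p(t))$ passes from the inside to the outside of $S$. Considering a geodesic between two such points with nearby parameters, we find $t_+$ with
\[ D(\psi(p(t_+)),S)\le4M\eta t_+.\]
The same argument for $-e$ gives a parameter $t_-$. Let $R=\max(t_+,t_-)$. The two points of $E$ that we found are at distance at least $R/2$, so (i) yields $R/(2M)\le C\rho+8M\eta R$. For small $\eta$ we get $R\le4MC\rho$, and $\psi(p(t_+))$ is within distance $\rho/10$ of $S$. The disc of radius $\rho/(10M)$ around $p(t_+)$ lies within distance $O(\rho)$ of $0$, so $E$ is $o(\rho)$-dense in it. This contradicts (ii). Since $M$ was arbitrary, the proof is complete.
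\end{proof}

\section{Maps which almost preserve lengths}
\label{sec:lengths}

Throughout this section $X$ is purely $2$-unrectifiable. Our aim is the following statement.

\begin{proposition}
\label{prop:lengths}
Let $f_0\colon X\to\R^3$ satisfy $\Lip f_0<1$ and let $\eps>0$. There is $L<1$ such that for every $\delta>0$ there exist $N$, a map $F=(f,G)\colon X\to\R^3\times\R^N$ and $\delta'>0$ with the following properties. We have $\Lip F<L$ and $\|f-f_0\|\le\delta$. Moreover, every continuous $\wt F$ with $\|\wt F-F\|\le\delta'$ satisfies
\[ \len(\wt F\omega)\ge\Delta(\omega)-\eps\quad\text{for all paths $\omega$ in $X$.}\]
\end{proposition}

We first show that curves through a common point are tangent to each other. This lets us treat one probability measure on curves at a time. A separation argument then handles all curves at once.

\subsection{There is only one tangent direction}

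\begin{lemma}
\label{lem:triod}
Let $\Phi\colon X\to\R^2$ be Lipschitz. Let $T$ be the set of $x\in X$ for which there are curves $\omega_1,\omega_2\colon[-1,1]\to X$ with $\omega_i(0)=x$ such that $(\Phi\omega_1)'(0)$ and $(\Phi\omega_2)'(0)$ exist and are linearly independent. Then $\Phi(T)$ has zero area.
\end{lemma}

\begin{proof}
For $x\in T$, take short initial parts of both halves of $\omega_1$ and of one half of $\omega_2$. We obtain three paths $\alpha_1^x,\alpha_2^x,\alpha_3^x$ from $x$, an integer $M$, and closed cones $C_1,C_2,C_3$ with rational sides which meet pairwise only at $0$, such that
\begin{equation}
\label{eq:cone}
\Phi(z)-\Phi(x)\in C_i\quad\text{and}\quad d(x,z)\le M|\Phi(z)-\Phi(x)|\qquad\text{for } z\in\alpha_i^x.
\end{equation}
In particular the paths meet only at $x$. Identify $X$ topologically with $\s^2$. Choose a rational round disc $B\ni x$ which all three paths leave, and stop them when they first hit $\partial B$. Choose disjoint rational arcs $J_1,J_2,J_3$ of $\partial B$ containing their endpoints. There are countably many possibilities for the data $(M,(C_i),B,(J_i))$.

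Let $x,y\in T$ have the same data. Pick $b_i\in J_i$ and a point $o$ outside $B$. We draw $K_{3,3}$ on the vertices $x,y,o$ and $b_1,b_2,b_3$. The edge from $x$ to $b_i$ follows $\alpha_i^x$ and then $J_i$, and similarly for $y$. The edges from $o$ are radial arcs outside $B$. By the Hanani--Tutte theorem, two edges without a common vertex intersect. The only possibility is that $\alpha_i^x$ and $\alpha_j^y$ share a point $z$ for some $i\ne j$. Since $C_i\cap C_j=\{0\}$, there is $c>0$ depending only on the cones such that
\[ |\Phi(x)-\Phi(y)|\ge c\big(|\Phi(z)-\Phi(x)|+|\Phi(z)-\Phi(y)|\big)\ge\frac cM\,d(x,y),\]
where we used \eqref{eq:cone}. Thus $T$ is a countable union of sets on which $\Phi$ is bi-Lipschitz. The same bounds hold on their closures, whose images have zero area by pure unrectifiability.
\end{proof}

Fix $f_0$ with $L_0=\Lip f_0<1$, and let $\eta>0$ be small compared to $1-L_0$. A compact set $K\subseteq X$ is \emph{straight} if there are a $1$-Lipschitz $\varphi\colon X\to\R$ and $v\in\R^3$ with $|v|\le L_0/(1-\eta)$ such that, for every curve $\omega$ and a.e.\ $t$ with $\omega(t)\in K$,
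\begin{equation}
\label{eq:straight}
|(\varphi\omega)'|\ge(1-\eta)|\omega'|\quad\text{and}\quad|(f_0\omega)'-v(\varphi\omega)'|\le\eta|\omega'|.
\end{equation}
Fix $\Lambda>0$ and let $\CC$ be the compact space of $1$-Lipschitz curves $[0,\Lambda]\to X$. For a probability measure $\Pi$ on $\CC$, let $\mu_\Pi$ be the image of $|\omega'|(t)\,dt\,d\Pi(\omega)$ under $(\omega,t)\mapsto\omega(t)$.

\begin{lemma}
\label{lem:straight}
There are finitely many disjoint straight sets whose union $K$ satisfies $\mu_\Pi(X\setminus K)\le\eta$.
\end{lemma}

\begin{proof}
Consider the countably many maps $\Phi=(\varphi_i,\phi)$, where $\phi$ is one of the $\varphi_j$ or a coordinate of $f_0$. For each of them, Lemma~\ref{lem:triod} gives a Borel null set $E_\Phi\supseteq\Phi(T)$, and (\ref{B}) gives a tangent field $\tau_\Phi$ on $E_\Phi$. Call $(\omega,t)$ \emph{regular} if $t$ is an interior time at which \eqref{eq:speed} holds and, for each $\Phi$, the derivative $(\Phi\omega)'(t)$ exists and lies in $\tau_\Phi(\Phi\omega(t))$ whenever $\Phi\omega(t)\in E_\Phi$. This is a Borel condition, and for each curve it holds at a.e.\ time. If two regular pairs lie over the same point of $X$, their $\Phi$-derivatives are linearly dependent. This follows from the definition of $\tau_\Phi$ if the point is mapped into $E_\Phi$, and from the definition of $T$ otherwise.

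Let $(\omega,t)$ be regular with $|\omega'|(t)>0$. By \eqref{eq:speed}, there are $i$ and a rational $v$ with $|v|\le L_0/(1-\eta)$ such that \eqref{eq:straight} holds at $(\omega,t)$ with $\varphi=\varphi_i$. Let $(\wt\omega,\wt t)$ be any other regular pair over the same point. Since $(\varphi_i\omega)'(t)\neq0$, the derivatives of $f_0$ and of all the $\varphi_j$ at $(\wt\omega,\wt t)$ are one and the same multiple of those at $(\omega,t)$. By \eqref{eq:speed}, the inequalities \eqref{eq:straight} hold at $(\wt\omega,\wt t)$ too.

Consequently, a compact set of regular pairs in $\CC\times[0,\Lambda]$ with positive speed and the same $(i,v)$ projects to a straight set. By inner regularity, countably many straight sets carry $\mu_\Pi$. Compact subsets of straight sets are straight, so a second use of inner regularity makes them disjoint.
\end{proof}

\subsection{Stretching a given family of curves}

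\begin{lemma}
\label{lem:flat}
Let $K\subseteq X$ be compact and let $\psi\colon X\to\R$ be $2$-Lipschitz. Suppose that $|(\psi\omega)'|\le\eta|\omega'|$ a.e.\ on $\omega^{-1}(K)$ for every curve $\omega$. Then $\psi$ is a uniform limit of $2$-Lipschitz functions, each of which is locally $\eta$-Lipschitz on a neighborhood of $K$.
\end{lemma}

\begin{proof}
Let $\rho$ equal $\eta$ on $K$ and $2$ elsewhere. Choose continuous functions $\rho_j\uparrow\rho$ with $\rho_j\ge\eta$ everywhere and $\rho_j=\eta$ near $K$. Let $\psi_j(x)$ be the infimum of $\psi(y)+\int_\omega\rho_j\,ds$ over all points $y$ and all curves $\omega$ from $y$ to $x$. Then $\psi_j\le\psi_{j+1}\le\psi$, and $\psi_j$ has the required Lipschitz bounds.

Fix $x$. Curves which almost attain the infima have bounded length, because $\rho_j\ge\eta$. A subsequence converges to a curve $\omega$ from some $y$ to $x$. Lower semicontinuity and monotone convergence give $\lim_j\psi_j(x)\ge\psi(y)+\int_\omega\rho\,ds\ge\psi(x)$. The convergence is uniform by equicontinuity.
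\end{proof}

Fix $\delta>0$. Call $F=(f,G)\colon X\to\R^3\times\R^N$ \emph{admissible} if $\Lip F\le1$ and $\|f-f_0\|\le\delta$. The dimension $N$ is arbitrary.

\begin{lemma}
\label{lem:onemeasure}
For each probability measure $\Pi$ on $\CC$ and each $\eps>0$ there is an admissible $F$ with $\int\len(F\omega)\,d\Pi\ge\int\len(\omega)\,d\Pi-\eps$.
\end{lemma}

\begin{proof}
Let $K_1,\dots,K_l$ be the sets of Lemma~\ref{lem:straight}, with union $K$ and data $(\phi_j,v_j)$. Applying Lemma~\ref{lem:flat} to the coordinates of $f_0-v_j\phi_j$, we approximate $f_0$ uniformly by $5$-Lipschitz maps $v_j\phi_j+\psi$ in which $\psi$ is locally $2\eta$-Lipschitz near $K_j$. Gluing such a map to $f_0$ raises the Lipschitz constant in a transition zone. We remove this defect by averaging over many disjoint zones.

Let $U^0$ be a union of disjoint open neighborhoods of the $K_j$. Given $U^{k-1}$, choose a Lipschitz cutoff $\chi$ with compact support in $U^{k-1}$ and equal to $1$ near $K$. On the part of $U^0$ around $K_j$, set
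\[ f^k=f_0+\chi\,(v_j\phi_j+\psi-f_0),\]
and set $f^k=f_0$ elsewhere. We take the approximations so close that $\|f^k-f_0\|\le\delta$ and $\Lip f^k\le6$. Let $U^k\subseteq\{\chi=1\}$ be an open neighborhood of $K$ on which the maps $\psi$ are locally $2\eta$-Lipschitz.

Let $f=m^{-1}\sum_{k=1}^mf^k$. Near any given point, all but at most one of the $f^k$ are $(L_0/(1-\eta)+2\eta)$-Lipschitz. Hence $\Lip f\le1$ for large $m$. On the part of $U^m$ around $K_j$, the map $f-v_j\phi_j$ is locally $2\eta$-Lipschitz.

Choose a Lipschitz cutoff $\chi$ with compact support in $U^m$ and equal to $1$ near $K$. Let $Z\colon\R\to\R$ be a sawtooth function with slopes $\pm1$ and $\|Z\|\Lip\chi\le\eta$. On the part of $U^m$ around $K_j$, set
\[ G=\big((1-3\eta)^2-|v_j|^2\big)^{1/2}\,\chi\,Z(\phi_j),\]
and set $G=0$ elsewhere. Along any curve, $F=(f,G)$ has speed at most $(1-3\eta)|\omega'|+3\eta|\omega'|$ a.e.\ in $U^m$, and the same speed as $f$ elsewhere. So $F$ is admissible. By \eqref{eq:straight}, its speed is at least $((1-3\eta)(1-\eta)-2\eta)|\omega'|$ a.e.\ in $K$. Therefore
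\[ \int\len(F\omega)\,d\Pi\ge(1-6\eta)\mu_\Pi(K)\ge\int\len(\omega)\,d\Pi-(6\Lambda+1)\eta.\qedhere\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lengths}}

\begin{lemma}
\label{lem:minimax}
For each $\eps>0$ there is an admissible $F$ with $\len(F\omega)\ge\Delta(\omega)-\eps$ for all $\omega\in\CC$.
\end{lemma}

\begin{proof}
Let $F_i=(f_i,G_i)$ be finitely many admissible maps and let $w_i\ge0$ sum to $1$. Put $f=\sum w_if_i$, and let $G$ consist of all the maps $\sqrt{w_i}(f_i-f)$ and $\sqrt{w_i}G_i$. Then $F=(f,G)$ satisfies
\[ |F(x)-F(y)|^2=\sum_iw_i|F_i(x)-F_i(y)|^2.\]
So $F$ is admissible and $\len(F\omega)\ge\sum w_i\len(F_i\omega)$.

Let $\CG$ be the set of continuous functions on $\CC$ which are bounded above by $\len(F\omega)-\Delta(\omega)+\eps$ for some admissible $F$. We have just shown that $\CG$ is convex. If it contained no strictly positive function, the Hahn--Banach theorem would give a probability measure $\Pi$ with $\int g\,d\Pi\le0$ for all $g\in\CG$. Take $F$ from Lemma~\ref{lem:onemeasure} for $\Pi$ and $\eps/2$. The function $\len(F\omega)$ is the increasing limit of the sums over dyadic partitions, and these are continuous in $\omega$. By monotone convergence some $g\in\CG$ has positive integral, a contradiction.
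\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lengths}]
Choose $a\in(\Lip f_0,1)$ with $(1-a)\diam X\le\eps/3$. Choose $b>0$ and $L<1$ with $a^2+b^2<L^2$. Let $\Lambda=1+2\diam(X)/(b\kappa)$. Apply Lemma~\ref{lem:minimax} to $f_0/a$ with error $\eps/3$, and call the resulting map $F_1$. Then
\begin{equation}
\label{eq:F1}
\len(aF_1\omega)\ge\Delta(\omega)-2\eps/3\quad\text{for }\omega\in\CC.
\end{equation}
We claim that $F=(aF_1,bH_r)$ and $\delta'=b\kappa r/4$ work for some $r\in(0,1)$, where $H_r$ is from Lemma~\ref{lem:scale}.

If not, for each $r$ there are a map $\wt F_r$ within $\delta'$ of $F$ and a path $\omega_r$ with $\len(\wt F_r\omega_r)<\Delta(\omega_r)-\eps$. Mark the successive times at which $\omega_r$ reaches distance $r$ from the previous marked point. Each step contributes at least $b\kappa r/2$ to $\len(\wt F_r\omega_r)$. The broken geodesic through the marked points and the endpoint thus has length at most $\Lambda$. After reparameterization it belongs to $\CC$ and stays within $2r$ of $\omega_r$. Along a sequence $r\to0$, the paths $\omega_r$ therefore converge uniformly to some $\omega\in\CC$. The first block of coordinates of $\wt F_r\omega_r$ converges uniformly to $aF_1\omega$. Lower semicontinuity gives $\len(aF_1\omega)\le\Delta(\omega)-\eps$, which contradicts \eqref{eq:F1}.
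\end{proof}

\section{Factoring through a Riemannian sphere}
\label{sec:factor}

The result of this section holds for every geodesic sphere $X$.

\begin{proposition}
\label{prop:factor}
Let $F\colon X\to\R^N$ satisfy $\Lip F<L<1$, and let $\eps>0$. There exist a smooth Riemannian sphere $W$, an $L$-Lipschitz near-homeomorphism $p\colon X\to W$, and a $1$-Lipschitz map $q\colon W\to\R^N$ with $\|qp-F\|\le\eps$.
\end{proposition}

It is easy to find polyhedra $W_n$ which satisfy this up to an additive error $1/n$ in the Lipschitz bound for $p$. The difficulty is to remove the error while keeping the target smooth. We will choose the $W_n$ with bounded total curvature, and then map all of them into one smooth sphere.

\subsection{Polyhedra with bounded curvature}

\begin{lemma}
\label{lem:poly}
Suppose that $\Lip F<L_1<1$. Let $A\subseteq X$ be a finite set of at least three points whose images under $F$ are affinely independent. For each $n$ there are a polyhedral sphere $(W_n,d_n)$, a homeomorphism $h_n\colon X\to W_n$, and a $1$-Lipschitz map $q_n\colon W_n\to\R^N$ such that
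\begin{enumerate}[(i)]
\item $q_nh_n=F$ on $A$;
\item $d_n(h_nx,h_ny)\le L_1d(x,y)+5/n$ for all $x,y\in X$;
\item all cone angles $\theta$ outside $h_n(A)$ are at least $2\pi$, and $\sum(\theta-2\pi)_+\le2\pi|A|$, where the sum is over all vertices;
\item the area of $W_n$ is bounded uniformly in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the triangulation of Lemma~\ref{lem:triang} with $\delta=1/n$. Among maps $F'$ from its vertices to $\R^N$ which agree with $F$ on $A$, minimize
\[ \sum_{xy}\Big(1+\frac{|F'(x)-F'(y)|^2}{d(x,y)^2}\Big)^m,\]
where the sum is over edges. For large $m$, comparison with $F$ shows that
\begin{equation}
\label{eq:edges}
|F'(x)-F'(y)|<L_1d(x,y)\quad\text{for every edge }xy.
\end{equation}
The first-order condition says that $F'$ is harmonic off $A$ for some positive edge weights.

We perturb the weights so that no triangle is degenerate, by the argument of Linial, Lov\'asz and Wigderson \cite{LLW}. The graph is $3$-connected, so the vertices of a given triangle are joined to $A$ by three disjoint paths, each meeting $A$ only at its end. If the weights on these paths tend to infinity, the harmonic extension at the three vertices tends to three affinely independent points. The squared area of the image triangle is thus a non-zero rational function of the weights. A small generic perturbation makes all these areas positive and preserves \eqref{eq:edges}.

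Glue the Euclidean triangles spanned by $F'$ to form $W_n$. Let $q_n$ be the natural map to $\R^N$, and let $h_n$ be a homeomorphism which respects the triangulations. Then (i) is clear, and (ii) follows from \eqref{eq:edges}. A vertex outside $A$ is mapped into the convex hull of its neighbors. The unit vectors towards its neighbors therefore form a closed spherical polygon which lies in no open hemisphere. Such a polygon has length at least $2\pi$, and this length is the cone angle. The Gauss--Bonnet formula gives the rest of (iii).

For (iv), fix a base point which is not a vertex, and a shortest path from it to each vertex. Any other point is reached by a shortest path whose last straight piece starts at the base point or at a vertex of angle $\theta\ge2\pi$. In the second case this piece makes angles at least $\pi$ with the fixed incoming path, which leaves an interval of directions of size $\theta-2\pi$. Hence the area is at most $\pi(1+|A|)(\diam W_n)^2$, and the diameter is bounded by (ii).
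\end{proof}

\subsection{Collapsing the set where a subharmonic function is small}

Let $\varrho_t$ be a standard radial mollifier supported in $B(0,t)\subseteq\C$. The Riesz measure of a subharmonic function is its Laplacian divided by $2\pi$. The next proof uses a version of Cartan's lemma.

\begin{lemma}
\label{lem:collapse}
For all $M,\eta>0$ there is $\vartheta>0$ with the following property. Let $u_n$ be subharmonic on a fixed neighborhood of a compact set $\Omega\subseteq\C$, with Riesz measures $\mu_n$ of mass at most $M$. Suppose that $u_n\to u$ in $L^1_{\mathrm{loc}}$ and that the Riesz measure of $u$ has no atom of mass $\vartheta$ or more. Let $t$ be small and $v=u*\varrho_t$. Then for all large $n$ there is a $1$-Lipschitz map $\Psi_n\colon\C\to\C$, a uniform limit of homeomorphisms, such that $\|\Psi_n-\mathrm{id}\|\le t$ and, for each $z\in\Omega$,
\[ \text{$\Psi_n$ is constant near $z$}\quad\text{or}\quad v(\Psi_n(z))\le u_n(z)+3\eta.\]
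\end{lemma}

\begin{proof}
Near $\Omega$, the function $u$ is the sum of a harmonic function and the logarithmic potential of a measure of mass at most $M$. Hence $|\nabla v|\le C_0M/t$ near $\Omega$ for small $t$, with $C_0$ universal. For small $t$ and large $n$ we also have $\mu_n(B(z,t))\le\vartheta$ for all $z\in\Omega$, and $|u_n*\varrho_t-v|\le\eta$ on $\Omega$.

Let $E_n=\{z\in\Omega:u_n(z)<v(z)-2\eta\}$. For $z\in E_n$, Jensen's formula gives
\[ \int_0^t\mu_n(B(z,r))\,\frac{dr}r\ge(u_n*\varrho_t-u_n)(z)>\eta.\]
So there is $r\le t$ with $\mu_n(B(z,r))>\frac\eta2(r/t)^{1/2}$, and then $r\le4t\vartheta\eta^{-2}\mu_n(B(z,r))$. By the Vitali covering lemma, $E_n$ is covered by open discs whose diameters sum to at most $40tM\vartheta\eta^{-2}$. Let $I$ and $J$ be the projections of their union to the two axes, and put
\[ \Psi_n(x,y)=\Big(\int_0^x\mathbf 1_{\R\setminus I},\ \int_0^y\mathbf 1_{\R\setminus J}\Big).\]
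This map is $1$-Lipschitz, and it is locally constant on the open set $I\times J\supseteq E_n$. Its strict convex combinations with the identity are homeomorphisms. It moves points by at most $80tM\vartheta\eta^{-2}$. If $\vartheta$ is small in terms of $M$ and $\eta$, this displacement is at most $t$ and changes $v$ by at most $\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:factor}}

It suffices to obtain the bound $4\eps$ for small $\eps$. We assume that $\diam X>3\eps$ and fix $x_1,x_2,x_3\in X$ at mutual distance more than $\eps$. Choose $L_1\in(\Lip F,L)$ and $\eta>0$ with $e^{4\eta}L_1<L$.

\emph{Step 1. Setup.} Choose $\eps_1\le\eps$ so that each Jordan curve in $X$ of diameter at most $\eps_1$ bounds a closed disc of diameter at most $\eps$. We may append coordinates to $F$ and discard them at the end. Appending small multiples of finitely many distance functions, we keep $\Lip F<L_1$ and arrange that, for some $\eps_2\in(0,\eps]$,
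\begin{equation}
\label{eq:sep}
|F(x)-F(y)|<2\eps_2\quad\Longrightarrow\quad d(x,y)\le\eps_1.
\end{equation}
Let $A$ be a finite $(\eps_2/10)$-net containing the $x_i$. Appending further small Lipschitz coordinates, we make the images of the points of $A$ affinely independent. Now apply Lemma~\ref{lem:poly}. By (i) and (ii), for large $n$,
\begin{equation}
\label{eq:close}
\|q_nh_n-F\|\le\eps_2/2.
\end{equation}

\emph{Step 2. Conformal coordinates.} Uniformize $W_n$ as $\wh\C=\C\cup\{\infty\}$ with the metric $e^{2u_n}|dz|^2$, so that $h_n$ sends $x_1,x_2,x_3$ to $0,1,\infty$. By (iii), $u_n$ is subharmonic off $h_n(A)$, and its Riesz measure $\mu_n$ there has mass at most $M=|A|$. We pass to subsequences freely. We may assume that $h_n(a)$ converges for each $a\in A$ and that $\mu_n$ converges weakly on $\wh\C$. Let $\vartheta$ be given by Lemma~\ref{lem:collapse}. Let $Z$ be the finite set consisting of the limits of the $h_n(a)$ and of the atoms of mass at least $\vartheta$ of the limiting measure.

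By (iv) and the sub-mean value property, the $u_n$ are locally uniformly bounded above on $\wh\C\setminus Z$. Since $|dq_n|\le e^{u_n}$, we may assume that $q_n$ converges locally uniformly there to a map $q_\infty$.

Fix $\rho>0$ small in terms of $\eps_2$, $|Z|$ and $N$. Let $\ell_n(r)$ be the $d_n$-length of the circle of radius $r$ around a point $z\in Z$, using the coordinate $1/z$ at infinity. By the Cauchy--Schwarz inequality and (iv), the integrals $\int\ell_n(r)^2\,dr/r$ are bounded. By Fatou's lemma we can choose small discs $D_z$ around the points $z\in Z$, with disjoint closures, such that along a subsequence each $\partial D_z$ has $d_n$-length at most $\rho$.

By \eqref{eq:sep} and \eqref{eq:close}, the Jordan curve $h_n^{-1}(\partial D_z)$ has diameter at most $\eps_1$. Its outer side contains two of the $x_i$, so
\begin{equation}
\label{eq:discs}
\diam h_n^{-1}(\overline{D_z})\le\eps.
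\end{equation}
The map $q_\infty$ is not constant. Otherwise \eqref{eq:sep} and \eqref{eq:close} would show that $h_n^{-1}(\wh\C\setminus\bigcup D_z)$ has diameter at most $\eps$ for large $n$, and \eqref{eq:discs} would give $\diam X\le3\eps$. In particular $u_n$ does not tend to $-\infty$ locally uniformly. By compactness for subharmonic functions \cite[Theorem~3.2.12]{Hor}, we may assume that $u_n\to u$ in $L^1_{\mathrm{loc}}(\wh\C\setminus Z)$.

\emph{Step 3. The sphere $W$ and the map $q$.} Each set $q_\infty(\partial D_z)$ has diameter at most $\rho$. Collapsing its projections on the coordinate axes gives a $1$-Lipschitz map $\Gamma\colon\R^N\to\R^N$ which is constant on each of these sets. It moves points by at most $\sqrt N|Z|\rho\le\eps$. Let $q=\Gamma q_\infty$ outside the discs $D_z$, and extend $q$ continuously by a constant on each disc.

Write $sD_z$ for the concentric disc with $s$ times the radius. Apply Lemma~\ref{lem:collapse} on $\Omega=\wh\C\setminus\bigcup\frac14D_z$ with a small $t$, obtaining $v$ and $\Psi_n$. We extend $\Psi_n$ by $\Psi_n(\infty)=\infty$. Let $\chi\colon\wh\C\to[0,1]$ be smooth, equal to $0$ on the discs $\frac23D_z$ and to $1$ outside the discs $D_z$. Let $g_0$ be the round metric. For a small $\lambda>0$, define $W$ to be $\wh\C$ with the smooth metric
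\[ g=\chi^2e^{2v}|dz|^2+\lambda^2g_0.\]
On $\Omega$ we have $u_n\le u_n*\varrho_t\to v$ uniformly, so $|dq_\infty|\le e^v$. Hence $q$ is $1$-Lipschitz on $W$.

\emph{Step 4. The map $p$.} Let $\Theta$ be a Lipschitz near-homeomorphism of $\wh\C$ which is the identity outside the discs $\frac23D_z$, maps each of them to itself, and collapses $\frac12D_z$ to its center. For small $t$, the map $\Theta\Psi_n$ is locally constant off $\Omega$. At a point $z\in\Omega$ where it is not locally constant, we have $v(\Psi_n(z))\le u_n(z)+3\eta$. Such a point is not a cone point, so $u_n$ is continuous there. Moreover, $\Theta$ only moves points where $\chi=0$. It follows that, for small $\lambda$ and all large $n$, the map $\Theta\Psi_n\colon W_n\to W$ is $e^{4\eta}$-Lipschitz.

The near-homeomorphisms $p_n=\Theta\Psi_nh_n$ thus satisfy
\[ d_W(p_nx,p_ny)\le e^{4\eta}\big(L_1d(x,y)+5/n\big).\]
A subsequence converges uniformly to an $L$-Lipschitz near-homeomorphism $p\colon X\to W$.

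Finally, $\|qh_n-F\|\le3\eps$ for large $n$. Outside the discs this follows from \eqref{eq:close} and the bound on $\Gamma$. Inside a disc we compare with a boundary point and use \eqref{eq:discs}. We have $q\Theta=q$, and $q$ is uniformly continuous and does not depend on $t$. For small $t$ we therefore get $\|qp_n-F\|\le4\eps$, and the same bound holds for $p$. \qed

\section{Completion of the proofs}
\label{sec:embed}

\subsection{Removing folds with the third dimension}

The first three coordinates of the map $q$ from the previous section will be close to an embedding, but they may fold on small scales. We now remove the folds with almost no increase in the Lipschitz constant. It is important that $\delta$ below does not depend on $W$.

\begin{lemma}
\label{lem:unfold}
Let $\Sigma\subseteq\R^3$ be a smoothly embedded sphere, $L<1$ and $\eps>0$. There is $\delta>0$ with the following property. Suppose that $W$ is a smooth Riemannian sphere, $q\colon W\to\R^3$ is $L$-Lipschitz, and $\|q-h\|<\delta$ for some homeomorphism $h\colon W\to\Sigma$. Then there is a smooth embedding $u\colon W\to\R^3$ with $\Lip u<1$ and $\|u-q\|<\eps$.
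\end{lemma}

\begin{proof}
Smoothing $q$ and projecting to $\Sigma$, we may assume that $q$ is a smooth map into $\Sigma$, at the cost of slightly increasing $L$ and $\delta$. By uniformization, $\Sigma$ has polar coordinates $(s,\theta)\in[0,\pi]\times\R/2\pi\mathbf Z$ in which its metric is $a^2(ds^2+\sin^2s\,d\theta^2)$, with $a$ smooth and positive. Write $\Xi(s,\theta)$ for the point with these coordinates, and $\mathbf n$ for the unit normal. Constants $C$ depend only on $\Sigma$.

Fix a small $\rho>0$, and then $\beta>0$ much smaller than $\rho^2$. Let $\sigma=s\circ q$, and take $\delta$ so small that $\|q-h\|\le\beta$ and $\|\sigma-s\circ h\|\le\beta$. Let $w_0,w_\pi\in W$ be the preimages of the poles under $h$.

\emph{Step 1. Untangling the latitude.} Let $t\in[2\rho,\pi-2\rho]$ be a regular value of $\sigma$. The component of $\{\sigma<t\}$ containing $w_0$ is a sphere with holes. Let $c_t$ be the boundary circle of the hole which contains $w_\pi$. The circles $c_t$ are nested. The connected set $\{s\circ h<t-\beta\}$ is disjoint from $c_t$, so it lies on the side of $w_0$. Likewise, $\{s\circ h>t+\beta\}$ lies on the side of $w_\pi$.

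By Sard's theorem, finitely many disjoint closed intervals of regular values cover all but length $\beta$ of $[2\rho,\pi-2\rho]$. Let $I$ be their union. Over each interval the circles $c_t$ sweep out a smooth annulus, with the product structure given by the gradient flow of $\sigma$. These annuli are disjoint and nested. So there is a diffeomorphism $k\colon W\to\Sigma$, with the same orientation as $h$ and the same values at $w_0,w_\pi$, which maps $c_t$ onto $\{s=t\}$ for all $t\in I$. In particular, $s\circ k=\sigma$ wherever $s\circ k\in I$.

Let $m_0\colon[0,\pi]\to[0,\pi]$ equal $0$ on $[0,2\rho]$, equal $\pi$ on $[\pi-2\rho,\pi]$, and be affine in between. The position of the circles $c_t$ gives $|m_0(s\circ k)-m_0(\sigma)|\le C\beta$ on $W$. For any $\zeta>0$, we can choose a smooth increasing diffeomorphism $m$ of $[0,\pi]$, affine near the endpoints, with
\[ \|m-m_0\|\le C\beta,\qquad m'\le1+C\rho,\qquad m'\le\zeta\text{ off }I.\]
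Put $\wt\sigma=m(s\circ k)$. Since $\sin m_0(s)\le\sin s$, we obtain
\begin{equation}
\label{eq:latitude}
|d\wt\sigma|\le(1+C\rho)|d\sigma|+O(\zeta),\qquad\sin\wt\sigma\le(1+\rho)\sin\sigma\ \text{ on }\{\rho\le\sigma\le\pi-\rho\}.
\end{equation}
The first inequality holds on each unit tangent vector, and $O(\zeta)$ may depend on $k$.

\emph{Step 2. Lifting the error in the longitude.} Let $\chi$ be a smooth cutoff which equals $1$ on $\{\rho\le\sigma\le\pi-\rho\}$ and has compact support in $\{\rho/2<\sigma<\pi-\rho/2\}$. On the latter set, $\theta\circ q$ is close to $\theta\circ h$, which is homotopic to $\theta\circ k$. Hence $\theta\circ q-\theta\circ k$ has a smooth real-valued lift there. Let $b$ be the product of this lift with $\chi$, extended by zero. For a small $\lambda>0$, define
\[ y=\Xi(\wt\sigma,\ \theta\circ k+b),\qquad u=y+\lambda\,b\,\mathbf n(y).\]
In tubular coordinates around $\Sigma$, the point $u$ determines $y$ and $b$. It therefore determines $\Xi(\wt\sigma,\theta\circ k)$, which is a diffeomorphism from $W$ to $\Sigma$. This recovery is smooth, as $b$ vanishes near $w_0$ and $w_\pi$. So $u$ is a smooth embedding.

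We have $\|y-q\|\le C\rho$. Where $\chi=1$, the maps $y$ and $q$ have the same longitude, so \eqref{eq:latitude} gives $|dy|\le(1+C\rho)|dq|+O(\zeta)$. Where $\chi<1$, the value $s\circ k$ lies below or above all of $I$. There $|d\wt\sigma|=O(\zeta)$ and $\sin\wt\sigma=O(\zeta)\sin(s\circ k)$, so $|dy|=O(\zeta)$. Thus $\Lip u\le(1+C\rho)L+O(\zeta)+O(\lambda)$. We conclude by choosing $\rho$ in terms of $\Sigma$, $L$ and $\eps$, and $\zeta,\lambda$ last.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For a smooth sphere $\Sigma\subseteq\R^3$, let $d_\Sigma$ be its intrinsic distance.

\begin{proposition}
\label{prop:step}
Let $X$ be a purely $2$-unrectifiable geodesic sphere, $f_0\in\CA(X)$ and $\eps>0$. There is $f_1\in\CA(X)$, with image $\Sigma_1$, such that $\|f_1-f_0\|\le\eps$ and
\[ d_{\Sigma_1}(f_1(x),f_1(y))\ge d(x,y)-\eps\quad\text{for all }x,y\in X.\]
\end{proposition}

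\begin{proof}
Let $\Sigma_0=f_0(X)$. Take $L<1$ from Proposition~\ref{prop:lengths} for $f_0$ and $\eps/2$. Take $\delta\le\eps/3$ from Lemma~\ref{lem:unfold} for $\Sigma_0$, $\sqrt L$ and $\eps/3$. Proposition~\ref{prop:lengths} now gives $F=(f,G)$ and $\delta'$, with $\|f-f_0\|\le\delta/3$.

Apply Proposition~\ref{prop:factor} to $F$ and rescale the metric of $W$. We obtain a near-homeomorphism $p\colon X\to W$ and a map $q$ on $W$, both $\sqrt L$-Lipschitz, with $\|qp-F\|<\min(\delta/3,\delta')$. The same strict inequality holds for every homeomorphism $p'$ close enough to $p$.

If $\alpha$ is a path in $W$ from $p'(x)$ to $p'(y)$, then $\omega=(p')^{-1}\alpha$ joins $x$ to $y$. By Proposition~\ref{prop:lengths},
\[ \len(\alpha)\ge\len(qp'\omega)\ge d(x,y)-\eps/2.\]
Letting $p'\to p$, we get
\begin{equation}
\label{eq:Wlower}
d_W(p(x),p(y))\ge d(x,y)-\eps/2.
\end{equation}

Let $q_0$ consist of the first three coordinates of $q$. Choose a homeomorphism $h_0\colon X\to\Sigma_0$ with $\|h_0-f_0\|<\delta/3$. Then $q_0$ is within $\delta$ of the homeomorphism $h_0(p')^{-1}\colon W\to\Sigma_0$. Lemma~\ref{lem:unfold} gives a smooth embedding of $W$ with Lipschitz constant less than $1$ which is within $\eps/3$ of $q_0$. By (\ref{D}), followed by smoothing in the $C^1$ topology, there is a smooth embedding $u\colon W\to\R^3$ within $2\eps/3$ of $q_0$ whose length distortion is as close to $1$ as we wish. Set $f_1=up$. Since $\Lip p<1$, we can arrange that $f_1\in\CA(X)$. We have $\|f_1-f_0\|\le\eps$, and the lower bound follows from \eqref{eq:Wlower}.
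\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:factor}, applied to a constant map, gives a Lipschitz near-homeomorphism from $X$ to a Riemannian sphere. Composing with a diffeomorphism onto a small round sphere shows that $\CA(X)\ne\emptyset$.

Fix $f_0\in\CA(X)$ and $\eps_1>0$. Given $f_{k-1}$ and $\eps_k$, let $f_k$ be provided by Proposition~\ref{prop:step}, with image $\Sigma_k$. In a thin tube around $\Sigma_k$, the nearest-point projection increases lengths by a factor as close to $1$ as we like. Hence there is $\delta_k>0$ such that every continuous $f$ with $\|f-f_k\|\le\delta_k$ satisfies
\begin{equation}
\label{eq:stable}
\len(f\omega)\ge\Delta(\omega)-2\eps_k\ \text{ for all paths }\omega,\qquad f(x)=f(y)\ \Longrightarrow\ d(x,y)\le2\eps_k.
\end{equation}
Set $\eps_{k+1}=\frac12\min(\eps_k,\delta_k)$.

The maps $f_k$ converge uniformly to a $1$-Lipschitz map $\iota$ with $\|\iota-f_0\|\le2\eps_1$. We have $\|\iota-f_k\|\le\delta_k$, so $\iota$ satisfies \eqref{eq:stable} for every $k$. It is therefore injective, and it is a homeomorphism onto its image by compactness. Moreover, $\len(\iota\omega)\ge\Delta(\omega)$ for every path. Summing this over the pieces of a partition gives $\len(\iota\omega)\ge\len(\omega)$. The reverse inequality holds because $\iota$ is $1$-Lipschitz. Thus $\iota$ is an isometric embedding.
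\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:bm} and~\ref{thm:lqg}]
Each of these spaces is a.s.\ a geodesic sphere, and it is purely $2$-unrectifiable by Theorem~\ref{thm:unrect}. Theorem~\ref{thm:main} gives the embedding $\iota$. Every path in its image is the image of a path of the same length, which yields the formula for $d$ in Theorem~\ref{thm:bm}.
\end{proof}

\end{document}
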